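\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\td}{\tilde}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Inelasticity of soliton reflection on star graphs]{On the exponentially small inelasticity of soliton reflection for the cubic focusing NLS on star graphs}
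\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A slow soliton of the cubic focusing NLS is reflected by the Kirchhoff vertex of a star graph with three or more edges. We prove that the reflection is not elastic, and we find the size of the defect. If the soliton has unit amplitude and speed $v$, then at all large times the $H^1$-distance of the solution from the set of solitons is $\exp(-(\pi/2+o(1))/v)$ as $v\to0$. The same law holds for a repulsive delta vertex, and in particular for the line with a delta potential. No nondegeneracy condition is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about an equation with solitons is what remains of a soliton after it has met an obstacle. The collision is called \emph{elastic} if a soliton comes out and nothing else does. Outside integrable models one expects some loss. In a slow collision, however, the loss may be smaller than every power of the speed, and then no order of perturbation theory shows whether it is there.

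We study this question for the cubic focusing nonlinear Schr\"odinger (NLS) equation on a star graph, the simplest model of a junction of optical or matter-wave guides (see \cite{Noja}). Adami, Cacciapuoti, Finco and Noja \cite{ACFN12} proved that on three edges with a Kirchhoff vertex the energy at fixed mass has no minimizer. Its infimum is approached by a soliton receding along one edge, and the stationary state is a saddle point at a higher level. They left the dynamical consequences for later study.

In this landscape the vertex is a barrier. The saddle is unstable \cite{KP}. A fast soliton splits at the vertex \cite{ACFN11}, as it does at a delta potential on the line \cite{HMZ}; see \cite{GHW,HZ} for other regimes of the latter model. Caliaro and Noja \cite{CN} have recently shown that a slow soliton is reflected up to a remainder which is small in $H^1$, on a large class of graphs and on the line with a repulsive potential. Their compactness argument gives no rate, and does not decide whether the remainder is present.

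For collisions between solitons, Martel and Merle \cite{MM11} proved inelasticity for the quartic KdV equation, where the defect is visible at a finite order. For two slow NLS solitons, Moutinho \cite{Mo} proved that the defect is $O(v^n)$ for every $n$, without a lower bound. Effects beyond all orders are understood in other problems, such as the splitting of separatrices \cite{GL} and small breathers \cite{SK,GGSZ}. There the lower bound depends on a Stokes constant, which is usually shown to be nonzero only generically or numerically.

Here we prove that the reflection of a slow soliton of unit amplitude leaves a remainder of size
\[
\exp\Big(-\frac{\pi/2+o(1)}{v}\Big)
\]
in $H^1$, for all later times (Theorem \ref{main}). To our knowledge, this is the first soliton collision for which the size of a defect beyond all orders is determined.

The exponent is easy to guess. The distance $X$ of the soliton from the vertex obeys approximately $\ddot X=Ce^{-2X}$, so the wave on the other edges is proportional to $e^{it}/\cosh vt$. At the nearest radiating frequency its Fourier transform is of order $e^{-\pi/2v}$. This is not a proof: near the poles $t=\pm i\pi/2v$ all orders of the expansion have the same size, and they could cancel. On a single half-line with a Robin condition, for instance, reflection is exactly elastic \cite{BH}.

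We linearize the equation on each edge by the Gelfand--Levitan--Marchenko formula, so that all the nonlinearity sits at the vertex. We then continue the incoming solution to complex times and compare it with its time reversal along an imaginary segment, as is done for separatrices. This gives the upper bound. For the lower bound we observe that, up to a phase, the incoming solution is antiperiodic in imaginary time. Hence the amplitude of the radiation, multiplied by an explicit hyperbolic cosine, extends to a holomorphic function of the frequency which has small growth and does not vanish at the frequency of the soliton. Such a function cannot be too small on an interval. This argument, in the spirit of Carlson's theorem, replaces the computation of a Stokes constant.

\section{Preliminaries}

We fix the notation and state the known results that we use. Constants in $O(\cdot)$ and $\lesssim$ never depend on $v$, and $v>0$ is always small in terms of the other parameters.

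\medskip\noindent
1. The star graph $\mathcal G$ consists of $N$ half-lines with a common origin. We consider
\begin{equation}\label{nls}
i\partial_tq_j+q_j''+2|q_j|^2q_j=0,\qquad q_1(0)=\dots=q_N(0),\qquad \sum_jq_j'(0)=\alpha q_1(0),
\end{equation}
and we assume throughout that
\[
N\ge2,\qquad\alpha\ge0,\qquad \varrho:=1-\frac2{N+\alpha}>0 .
\]
For $N=3$ and $\alpha=0$, the function $\sqrt2\,q$ solves the equation of \cite{ACFN12}. For $N=2$ we have the line with a repulsive delta potential. The problem is globally well posed in the space of $H^1$ functions that are continuous at the vertex, and it conserves
\[
M=\|q\|_2^2,\qquad E=\|q'\|_2^2-\|q\|_4^4+\alpha|q_1(0)|^2
\]
(see \cite{ACFN11,CFN}). As usual, identities are computed for $H^2$ solutions and extended by density. Distances are measured in $\bigoplus_jH^1(\R^+)$.

\medskip\noindent
2. On the line, the soliton
\[
\Sigma_{\eta,\xi}(x;y,\theta)=\eta\sech(\eta(x-y))\,e^{i(\xi x+\theta)}
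\]
is a solution when $y=2\xi t$ and $\theta=(\eta^2-\xi^2)t$. Its \emph{orbit} is obtained by varying $y$ and $\theta$. With $P=\im\int\bar uu'$, it has $(M,P,E)=2\eta(1,\xi,\xi^2-\eta^2/3)$. On $\mathcal G$ we identify it with $(\Sigma_{\eta,\xi}|_{\R^+},0,\dots,0)$.

We use two results of Weinstein \cite{W85,W86}, for $(\eta,\xi)$ near $(1,0)$. First, the Hessian of $E+(\eta^2+\xi^2)M-2\xi P$ at the soliton is coercive in $H^1(\R)$ on the symplectic orthogonal of the four-dimensional tangent space to the family of solitons. Second, for $u$ near the orbit,
\begin{equation}\label{wein}
\dist_{H^1}(u,\text{orbit})^2\lesssim|\Delta M|+|\Delta P|+|\Delta E|,
\end{equation}
where $\Delta M=M(u)-M(\Sigma_{\eta,\xi})$, and so on.

\medskip\noindent
3. For $0<c\le1/4$ let $\cY=\cY_c$ be the Hilbert space with squared norm $|f(0)|^2+\int_0^\infty e^{2cy}|f|^2dy$. We write $(f,g)=\int_0^\infty fg$. The Hankel operator $(H_fg)(y)=\int_0^\infty f(y+s)g(s)\,ds$ is compact on $L^2(\R^+)$, with norm $\lesssim\|f\|_\cY$. When $I+H_FH_{\td F}$ is invertible, put
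\[
K=(I+H_FH_{\td F})^{-1}F,\qquad \cN(F,\td F)=K(0)=F(0)-(F,H_{\td F}K),
\]
and let $\cN_1(F,\td F)$ be the derivative of $\cN(F(x+\cdot),\td F(x+\cdot))$ at $x=0$. For small data, $\cN=F(0)$ and $\cN_1=F'(0)$ up to cubic terms. We call the data \emph{real} if $\td F=\bar F$. Then $H_{\td F}=H_F^*$, so the inverse exists and has norm at most $1$.

The Gelfand--Levitan--Marchenko formula \cite{ZS,ARS} states the following. If $F(y,t)$ is a smooth solution of $iF_t+F''=0$ on $y\ge0$, decaying exponentially in $y$ with its derivatives, then
\begin{equation}\label{glm}
q(x,t)=\cN\big(F(x+\cdot,t),\bar F(x+\cdot,t)\big)
\end{equation}
solves $iq_t+q''+2|q|^2q=0$ on $x\ge0$. The profile $F=\Phi e^{-\ka y}$ gives a soliton with $\eta-i\xi=\ka$, centered at $\eta^{-1}\log(|\Phi|/2\eta)$.

\medskip\noindent
4. For $u=\Sigma_{\eta,\xi}$, the Zakharov--Shabat problem
\[
\psi'=\begin{pmatrix}-iz&u\\-\bar u&iz\end{pmatrix}\psi
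\]
on the line has the simple eigenvalue $z=(-\xi+i\eta)/2$. Let $u$ be $H^1$-close to a soliton centered at $y$, with $(\eta,\xi)$ near $(1,0)$. By perturbation theory there is one eigenvalue $z(u)$ near $i/2$. It is a smooth function of $u$, conserved by the NLS flow on the line. Its gradient is quadratic in the normalized eigenfunction, and is $O(e^{-|x-y|/2})$.

Let $\Sigma[u]$ be a soliton with eigenvalue $z(u)$, and compute $\Delta M,\Delta P,\Delta E$ with respect to it. For Schwartz $u$ the trace formulas (see \cite[Section 1]{KT}) give
\[
(\Delta M,\Delta P,\Delta E)=\int(1,\xi,\xi^2)\,d\nu(\xi)+\sum_l2\eta_l(1,\xi_l,\xi_l^2-\eta_l^2/3).
\]
Here $\nu\ge0$, the sum is over the other eigenvalues, and $0<\eta_l\le2\|u\|_\infty\le3$. Hence $\cR(u):=\Delta E+5\Delta M$ satisfies
\begin{equation}\label{trace}
|\Delta M|+|\Delta P|+|\Delta E|\lesssim\cR(u),
\end{equation}
and this extends to $H^1$ by density. Since $\cR$ is smooth, nonnegative and zero on solitons, \eqref{wein} yields
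\begin{equation}\label{equiv}
\dist_{H^1}(u,\text{orbit of }\Sigma[u])^2\lesssim\cR(u)\lesssim\dist_{H^1}(u,\text{solitons})^2 .
\end{equation}

\section{Results}

From now on $\om=1-v^2/4$.

\begin{definition}
An \emph{incoming soliton} of speed $v$ is a solution of \eqref{nls} such that, for every $n$,
\[
\|q(t)-\Sigma_{1,-v/2}(\cdot\,;-vt,\om t)\|_{H^1}=O(|t|^{-n})\qquad\text{as }t\to-\infty .
\]
Its \emph{defects} are
\[
d(t)=\inf_{y,\theta}\|q(t)-\Sigma_{1,v/2}(\cdot\,;y,\theta)\|_{H^1},\qquad
d_*(t)=\inf_{\eta,\xi,y,\theta}\|q(t)-\Sigma_{\eta,\xi}(\cdot\,;y,\theta)\|_{H^1}.
\]
\end{definition}

Thus $d$ measures the distance from an exact reflection, and $d_*$ the distance from any soliton on the first edge.

\begin{theorem}\label{main}
For small $v$ there is exactly one incoming soliton of speed $v$. For every $\gamma>0$ there is $v_\gamma>0$ such that, for $0<v<v_\gamma$ and all $t\ge20/v^2$,
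\[
e^{-(\pi/2+\gamma)/v}\le d_*(t)\le d(t)\le e^{-(\pi/2-\gamma)/v}.
\]
\end{theorem}

The proof takes five steps.

\subsection{Reduction to the vertex}

We look for a solution with $q_2=\dots=q_N$, where $q_1$ and $q_2$ are given by \eqref{glm} with the profiles $e^{i\om t}F_1$ and $e^{i\om t}F_2$. We must solve
\begin{equation}\label{lin}
i\partial_tF_j+F_j''-\om F_j=0
\end{equation}
together with
\begin{equation}\label{vertex}
\begin{split}
\cN(F_1,\td F_1)&=\cN(F_2,\td F_2),\\
\cN_1(F_1,\td F_1)+(N-1)\cN_1(F_2,\td F_2)&=\alpha\,\cN(F_2,\td F_2).
\end{split}
\end{equation}
For complex $t$ we treat $F_j$ and $\td F_j$ as independent. Every definition and equation has a \emph{companion}, obtained by exchanging the quantities with and without a tilde and replacing $i$ by $-i$. The companions are always understood.

The profile $F_1$ will be large, because the soliton is far from the vertex. The next lemma deals with such profiles. We put $b=\ka+\td\ka$ and $(\partial-\td\ka)^{-1}f=-\int_0^\infty e^{-\td\ka s}f(\cdot+s)\,ds$.

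\begin{lemma}\label{rank}
Let $F=\Phi e^{-\ka y}+f$ and $\td F=\td\Phi e^{-\td\ka y}+\td f$, with $\ka,\td\ka$ near $1$. If $U=(1/\Phi,1/\td\Phi,f,\td f)$ is small in $\C^2\times\cY^2$, then $\cN(F,\td F)$ is defined, is analytic in $(U,\ka,\td\ka)$, and
\[
\cN=b^2/\td\Phi+(\Pi f)(0)+O(|U|^2),\qquad \Pi=(\partial+\ka)^2(\partial-\td\ka)^{-2}.
\]
Likewise $\cN_1$ is analytic in $(U,f',\td f',\ka,\td\ka)$, with linear part $\td\ka b^2/\td\Phi+(\Pi f)'(0)$. For real data and small $(f,f')$, both $\cN$ and $\cN_1$ are Lipschitz in $(f,f')\in\cY^2$, uniformly in $\Phi\in\C$.
\end{lemma}

\begin{proof}
Put $g=e^{-\ka y}$, $\td g=e^{-\td\ka y}$, $K_1=H_{\td F}K$, $a=\Phi(1-(g,K_1))$ and $a_1=\td\Phi(\td g,K)$. Since $H_g=g\,(g,\cdot)$, the equation for $K$ is equivalent to the linear system
\begin{gather*}
K=ag+f-H_fK_1,\qquad K_1=a_1\td g+H_{\td f}K,\\
(g,K_1)=1-a/\Phi,\qquad(\td g,K)=a_1/\td\Phi .
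\end{gather*}
At $U=0$ it is invertible, because $(g,\td g)=1/b$. The solution there is $K=0$, $a=0$, $K_1=b\td g$, $a_1=b$. So the system is invertible for small $U$, with an analytic solution. To first order,
\[
K=ag+f-bH_f\td g,\qquad a=b^2/\td\Phi-b(\td g,f)+b^2(\td g,H_f\td g).
\]
Thus $K(0)=b^2/\td\Phi+f(0)-2b(\td g,f)+b^2(y\td g,f)$ to first order. This is the stated formula, since $\Pi=(1+b(\partial-\td\ka)^{-1})^2$.

Translation by $x$ replaces $\Phi$ by $\Phi e^{-\ka x}$ and $f$ by $f(x+\cdot)$, which gives the claim on $\cN_1$. The last claim follows from analyticity when $|\Phi|$ is large, and from $\|(I+H_FH_F^*)^{-1}\|\le1$ otherwise.
\end{proof}

Fix constants $\ka,\td\ka=1+O(v)$, set $G=(\partial-\td\ka)^{-2}F_1$, and introduce the coordinates
\begin{equation}\label{coord}
\mu_0=vG(0),\quad\mu_1=(\partial+\ka)G(0),\quad vW_1=(\partial+\ka)^2G,\quad vW_2=F_2 .
\end{equation}
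Let $L=(1-b\mathcal E)^2$, where $\mathcal Ef=\int_0^ye^{-\ka(y-s)}f(s)\,ds$. Then $L$ is bounded on $\cY$, $\Pi L=I$, and
\begin{equation}\label{F1}
F_1=(\Phi+\Phi_1y)e^{-\ka y}+vLW_1,\qquad\Phi=\frac{b^2\mu_0}v-2b\mu_1,\qquad\Phi_1=b^2\mu_1 .
\end{equation}
Let $\tau=vt$, and denote $\partial_\tau$ by a dot. The function $F_1$ solves \eqref{lin} if and only if $W_1$ does and
\begin{equation}\label{ode}
\begin{split}
i\dot\mu_0&=v^{-1}(\om-\ka^2)\mu_0+2\ka\mu_1-vW_1(0),\\
i\dot\mu_1&=v^{-1}(\om-\ka^2)\mu_1-W_1'(0)+\ka W_1(0).
\end{split}
\end{equation}
Indeed, these conditions say that $(i\partial_t+\partial^2-\om)G$ is annihilated by $(\partial+\ka)^2$ and has zero Cauchy data at $y=0$.

To apply Lemma \ref{rank}, rewrite \eqref{F1} as
\begin{equation}\label{F1b}
\begin{gathered}
F_1=\Phi e^{-\ka_1y}+f,\qquad\ka_1=\ka-\Phi_1/\Phi,\\
f=vLW_1-\Phi\big(e^{\Phi_1y/\Phi}-1-\Phi_1y/\Phi\big)e^{-\ka y}.
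\end{gathered}
\end{equation}
Put
\[
A=1/\td\mu_0,\qquad B=\mu_1^2/\mu_0 .
\]
Let $Z$ be the list $(A,B,W_1,W_2)$ and let $\vartheta=\mu_1/\mu_0$, each together with its companion. Then $1/\Phi$, $f$ and $\ka_1$ are analytic in $(vZ,v\vartheta,\ka,\td\ka)$, and the first two vanish when $Z=0$. Since $\Pi(y^2e^{-\ka y}/2)=b^{-2}e^{-\ka y}$, the leading part of $\Pi f$ is $v(W_1-Be^{-y})$. Hence, for bounded $Z$ and $\vartheta$, \eqref{vertex} becomes
\begin{equation}\label{vert}
\begin{split}
W_1(0)-W_2(0)+A-B&=vR,\\
W_1'(0)+(N-1)W_2'(0)-\alpha W_2(0)+A+B&=vR_1 .
\end{split}
\end{equation}
Here $v^2R$ is a fixed convergent power series in $(vZ,v\vartheta,\ka-1,\td\ka-1)$, which vanishes for $Z=0$ and has no linear term. The same holds for $v^2R_1$, with $W_j'$ and $\td W_j'$ added to $Z$. In particular, $R$, $R_1$ and their derivatives are bounded on bounded sets, uniformly in $v$.

\subsection{The incoming solution at complex times}

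For $0<\ve<1/10$ let
\[
D=\{\tau\in\C:\ \re\tau\le\ve,\ \ |\im\tau|+\re\tau\le\pi/2-2\ve\},\qquad\varphi(\tau)=2\sqrt\varrho\,\cosh\tau .
\]

\begin{prop}\label{complex}
Take $\ka=1+iv/2$ and $\td\ka=\bar\ka$. The system \eqref{lin}, \eqref{vertex} has a solution, holomorphic in the interior of $D$, such that
\begin{equation}\label{asym}
\mu_0=\varphi,\qquad\mu_1=i\sqrt\varrho\,e^\tau,\qquad W_2(0)=\frac{1-\varrho}\varphi,\qquad W_2'(0)=-\frac{1-\varrho}\varphi
\end{equation}
up to errors $O(v|e^\tau|)$. At any fixed distance from $\partial D$ one has $|\partial_y^nW_j|\lesssim|e^\tau|e^{-2y/3}$ for every $n$. The data are real for real $\tau$, do not depend on $\ve$, and satisfy
\begin{equation}\label{anti}
F_j(\cdot,\tau+i\pi)=-F_j(\cdot,\tau)\qquad\text{whenever }\tau,\ \tau+i\pi\in D .
\end{equation}
\end{prop}

\begin{proof}
\emph{Spaces.} Let $\mathcal C=\{\zeta:|\im\zeta|\le\re\zeta\}$. On this cone,
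\[
h(\zeta):=\sup_{\tau\in D}\re(\zeta\tau)=\ve\re\zeta+(\pi/2-3\ve)|\im\zeta|
\]
is subadditive. Consider functions $g(\tau)=\int_{\mathcal C}e^{\zeta\tau}dm(\zeta)$ on $D$, with the norm $\inf\int\rho\,e^h\,d|m|$, the infimum being over the measures that represent $g$. The weights $\rho=1$, $(1+v|\zeta|)^{1/2}$ and $1+|\zeta|$ define Banach algebras $\cA^0\supset\cA^{1/2}\supset\cA^1$. We also use their $\cY$-valued versions. Convergent power series act on small elements of these spaces.

The function $g=e^{2\tau}/(1+e^{2\tau})$ belongs to $\cA^1$. To see this, write Cauchy's formula on $\partial(D+\ve)$, along which $g$ decays exponentially. For each point $\tau'$ of that boundary there is a unit vector $\zeta_0\in\mathcal C$ with $\re(\zeta_0\tau')\ge h(\zeta_0)+\ve/\sqrt2$. Therefore
\[
\frac1{\tau'-\tau}=\zeta_0\int_0^\infty e^{r\zeta_0(\tau-\tau')}dr
\]
is bounded in $\cA^1$ uniformly in $\tau'$. In particular, $1/\varphi\in e^\tau\cA^1$.

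If $a(\zeta)$ is holomorphic and polynomially bounded on $\re\zeta\ge1/2$, we let $a(\partial_\tau)$ act on $e^\tau\cA^0$ by multiplying the representing measure, which lives on $1+\mathcal C$. The result does not depend on that measure, because by Laplace inversion it is a derivative of a convolution $\int_0^\infty k(s)g(\tau-s)\,ds$.

We apply this to functions of $\Lambda=\sqrt{\om-iv\zeta}$. On $1+\mathcal C$,
\begin{equation}\label{symb}
\re\Lambda\ge\sqrt{\om/2}>2/3,\qquad|\Lambda|\simeq(1+v|\zeta|)^{1/2},\qquad|\Lambda-1|\lesssim v|\zeta| .
\end{equation}
For the first bound, write $\Lambda=l_1-il_2$. The inequality $\re\zeta\ge-\im\zeta$ then reads $2l_1^2-(l_1-l_2)^2\ge\om$. Note that $e^{-y\Lambda}g$ solves \eqref{lin} for any $g\in e^\tau\cA^0$.

\emph{Fixed point.} We take as unknowns $x_0,x_1\in e^\tau\cA^1$ and $x_2,x_3\in e^\tau\cA^{1/2}$, with their companions, and set
\begin{gather*}
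\mu_0=\varphi+x_0,\qquad\mu_1=i\sqrt\varrho\,e^\tau+x_1,\\
W_1=e^{-y\Lambda}(B-\varrho A+x_2),\qquad W_2=e^{-y\Lambda}\big((1-\varrho)A+x_3\big).
\end{gather*}
For $x$ in a small ball, independent of $v$, we have uniform bounds for
\[
A,B\in e^\tau\cA^1,\quad\vartheta\in\cA^1,\quad W_j\in e^\tau\cA^{1/2}(\cY),\quad W_j'\in e^\tau\cA^0(\cY).
\]
Hence $R\in e^\tau\cA^{1/2}$ and $R_1\in e^\tau\cA^0$ are uniformly bounded and Lipschitz in $x$. In this proof, $O(v)$ denotes a map of $x$ whose size and Lipschitz constant are $\lesssim v$.

The conditions \eqref{vert} are equivalent to
\begin{gather*}
(N\Lambda+\alpha)W_2(0)=\Lambda(A-B-vR)+A+B-vR_1,\\
W_1(0)=W_2(0)-A+B+vR .
\end{gather*}
Divide the first by $N\Lambda+\alpha$. The symbols $\Lambda/(N\Lambda+\alpha)$ and $1/(N\Lambda+\alpha)$ differ from $1/(N+\alpha)$ by $O(v|\zeta|/|\Lambda|)$. So these conditions read
\begin{equation}\label{fast}
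(x_2,x_3)=O(v)\qquad\text{in }e^\tau\cA^{1/2}.
\end{equation}
Since $\om-\ka^2=-iv$, equations \eqref{ode} become, after we insert \eqref{fast} and use \eqref{symb},
\begin{equation}\label{slow}
\dot\mu_0+\mu_0+2i\mu_1=O(v),\qquad\dot\mu_1+\mu_1+2i(B-\varrho A)=O(v)\qquad\text{in }e^\tau\cA^0 .
\end{equation}
The left-hand sides vanish at $x=0$, where $B-\varrho A=-\sqrt\varrho\,e^\tau$. Their linearization in $(x_0,x_1,\td x_0,\td x_1)$ has the form
\[
\partial_\tau+1+M_0+e^{2\tau}M_1(\tau),
\]
with $M_0$ constant and nilpotent, and $M_1\in\cA^0$. On $e^{(2n+1)\tau}\cA^0$ the inverse of $\partial_\tau+1+M_0$ has norm $\lesssim1/(n+1)$. The $n$-th term of the Neumann series is therefore bounded by $C^n/n!$, and the linearization has a bounded inverse from $e^\tau\cA^0$ to $e^\tau\cA^1$.

By the contraction principle, \eqref{fast} and \eqref{slow} have a unique solution in a small ball, and its norm is $O(v)$. This gives \eqref{asym}, and \eqref{symb} gives the bounds on $W_j$.

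\emph{Symmetries.} Uniqueness gives $\td F_j(\tau)=\overline{F_j(\bar\tau)}$. The construction also works on $D-\pi$. Restriction and the translation $\tau\mapsto\tau+i\pi$ are bounded from the algebras on $D$ to those on $D-\pi$. The equations are autonomous and odd, and $\varphi$ and $e^\tau$ change sign under that translation. So uniqueness on $D-\pi$ and analytic continuation give \eqref{anti}. Restriction to $D-\pi$ also shows that the solutions for two values of $\ve$ agree.
\end{proof}

For real $\tau<\ve$, formula \eqref{glm} now defines a solution $q^-$ of \eqref{nls}. We extend it to all times by the flow. For $\tau\le\ve/2$, the terms of \eqref{F1b} satisfy
\[
\Phi=\frac{4\varphi}v\big(1+O(ve^{2\tau})\big),\qquad\ka_1=\ka+O(ve^{2\tau}),\qquad|f|+|f'|\lesssim ve^\tau e^{-y/2}.
\]
By Cauchy's estimates the first two relations can be differentiated in $\tau$. By the last part of Lemma \ref{rank}, $q^-$ is within $O(ve^\tau)$ in $H^1$ of the soliton generated by $e^{i\om t}\Phi e^{-\ka_1y}$. Let $X$ be the center of that soliton, and put $\theta=\om t+\arg\Phi+X\im(\ka-\ka_1)$. Then
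\begin{equation}\label{real}
\begin{gathered}
\|q^-(t)-\Sigma_{1,-v/2}(\cdot\,;X,\theta)\|_{H^1}+|X_t+v|+|\theta_t-\om|\lesssim ve^{vt},\\
X=\log(1/v)-vt+O(1).
\end{gathered}
\end{equation}
So $q^-(t+t_*)$ is, up to a constant phase, an incoming soliton, for some
\begin{equation}\label{tstar}
t_*=v^{-1}\big(\log(1/v)+O(1)\big)>0 .
\end{equation}

\subsection{The upper bound at the turning time}

We now describe the same solution in the coordinates \eqref{coord} with $\ka=\td\ka=1$, which commute with complex conjugation. The function $W_2$ is unchanged. Inserting \eqref{F1} into \eqref{coord}, we see that the new $\mu_1$ equals the old $\mu_1-i\mu_0/2$ up to $O(v)$. Thus, on compact subsets of the interior of $D$,
\begin{equation}\label{new}
\mu_0=\varphi+O(v),\qquad\mu_1=i\sqrt\varrho\,\sinh\tau+O(v),\qquad|\partial_y^nW_j|\lesssim e^{-y/2}.
\end{equation}
In particular $\im(\mu_1/\mu_0)$ vanishes at some real $\tau_0=O(v)$. We move the origin of $\tau$ to $\tau_0$, and multiply the $F_j$ by a constant phase $1+O(v)$, so that $\mu_0(0)$ and $\mu_1(0)$ are real. This changes $q^-$ by a time shift and a phase. The relations \eqref{anti}--\eqref{new} and the formulas for $W_2$ in \eqref{asym} remain valid, with $D$ shifted by $O(v)$.

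Define the time reversal
\[
q^+(t)=\overline{q^-(-t)},\qquad F_j^+(\tau)=\td F_j^-(-\tau).
\]
It is a solution that tends to a pure outgoing soliton as $t\to+\infty$. It also satisfies \eqref{new}, and $\mu^+(0)=\mu^-(0)$. For $t=is$, $|s|\le\sigma:=(\pi/2-3\ve)/v$, put
\[
V_j(y,s)=W_j^--W_j^+,\qquad\nu(s)=\mu^--\mu^+ .
\]

\begin{prop}\label{upper}
For every $\ve\in(0,1/10)$ and $\beta\in(0,1)$,
\begin{equation}\label{vertical}
\int_{|s|\le\sigma-1}e^{-2\beta|s|}\big(|V_2(0,s)|^2+|V_2'(0,s)|^2\big)\,ds\lesssim e^{-2\beta\sigma}.
\end{equation}
Moreover, for every $\gamma>0$ and small $v$,
\[
\|q^-(0)-q^+(0)\|_{H^1}\le e^{-(\pi/2-\gamma)/v}.
\]
\end{prop}

\begin{proof}
We use $\cY=\cY_c$ with $c<\sqrt{1-\beta}/2$. By \eqref{lin}, $\partial_sV_j=\om V_j-V_j''$, and the companion equation has the opposite sign. Subtracting the conditions \eqref{vert} for the two solutions gives
\[
V_1(0)-V_2(0)=r,\qquad V_1'(0)+(N-1)V_2'(0)-\alpha V_2(0)=r_1,
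\]
where
\[
r=\ell_1(\nu)+v\ell_2(V),\qquad r_1=\ell_3(\nu)+v\ell_4(V,V').
\]
Here $\nu$ and $V$ include their companions. The $\ell_i$ are linear functionals depending on $s$, bounded together with their $s$-derivatives. This follows from the mean value formula, since by \eqref{new} $\mu_0$ stays away from zero on the chord joining the two solutions. By \eqref{new} and Cauchy's estimates, $V$, $V'$ and $\nu$ are bounded with all their $s$-derivatives.

Let $\chi(s)$ be a cutoff supported in $|s|<\sigma$ and equal to $1$ on $|s|\le\sigma-1$. The two-sided Laplace transform $\hat V_j(y,\zeta)$ of $\chi V_j$ solves
\[
\lambda^2\hat V_j-\hat V_j''=\hat S_j,\qquad\lambda=\sqrt{\om-\zeta},\qquad S_j=-(\partial_s\chi)V_j .
\]
For $|\re\zeta|\le\beta$ we have $\re\lambda-c\gtrsim|\lambda|\simeq(1+|\zeta|)^{1/2}$. The solution is the convolution of $\hat S_j$ with $e^{-\lambda|y|}/2\lambda$, plus a multiple of $e^{-\lambda y}$. The two multiples are fixed by the vertex conditions, whose determinant is $N\lambda+\alpha$ up to sign. The solution operator is thus holomorphic in $\zeta$, and
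\begin{equation}\label{resolv}
|\lambda|\,\|\hat V\|_\cY+\|\hat V'\|_\cY\lesssim|\lambda|\,|\widehat{\chi r}|+|\widehat{\chi r_1}|+|\lambda|\,\|\hat S\|_\cY .
\end{equation}
The same holds for the companions, with $\lambda=\sqrt{\om+\zeta}$.

Write $[g]_a=\|g/\cosh\beta s\|_{H^a(\R)}$. For $g$ of compact support and a symbol $m$ holomorphic on the strip,
\[
\frac{m(\partial_s)g}{\cosh\beta s}=\frac12\sum_\pm(1\pm\tanh\beta s)\,m(\partial_s\pm\beta)\frac g{\cosh\beta s}.
\]
Put $\mathcal Z=[\chi V]_{1/2}+[\chi V']_0$. Plancherel's theorem and \eqref{resolv} give
\[
\mathcal Z\lesssim[\chi r]_{1/2}+[\chi r_1]_0+[S]_{1/2}\lesssim[\chi\nu]_1+v\mathcal Z+e^{-\beta\sigma}.
\]
On the other hand, $\nu(0)=0$, and \eqref{ode} gives $|\partial_s\nu|\lesssim v(|\nu|+\|V\|_\cY+\|V'\|_\cY)$. By Young's inequality the map $g\mapsto\int_0^sg$ is bounded for $[\,\cdot\,]_0$. Hence
\[
[\chi\nu]_1\lesssim v[\chi\nu]_0+v\mathcal Z+e^{-\beta\sigma}.
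\]
For small $v$ we conclude that $\mathcal Z\lesssim e^{-\beta\sigma}$, which contains \eqref{vertical}.

Interpolating on $|s|\le1$ with the bounds on higher $s$-derivatives, we get
\[
\|V(\cdot,0)\|_\cY+\|V'(\cdot,0)\|_\cY\lesssim e^{-\beta^2\sigma}.
\]
At $t=0$ the two solutions have the same $\Phi$ and $\ka_1$ in \eqref{F1b}. We apply the Lipschitz bound of Lemma \ref{rank} to their translates, and use $\int_0^\infty\|g(x+\cdot)\|_\cY^2dx\lesssim\|g\|_\cY^2$. This gives $\|q^-(0)-q^+(0)\|_{H^1}\lesssim e^{-\beta^2\sigma}$. It remains to take $\ve$ and $1-\beta$ small.
\end{proof}

\subsection{The lower bound at the turning time}

\begin{prop}\label{lower}
For every $\gamma>0$ there is $\beta\in(0,1)$ with the following property. If $v$ is small and $t_1,\theta_1$ are real numbers with $|t_1|+|\theta_1|\le e^{-\beta\pi/2v}$, then
\[
\|q_2^-(0)-e^{i\theta_1}q_2^+(t_1)\|_{L^2}\ge e^{-(\pi/2+\gamma)/v}.
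\]
\end{prop}

\begin{proof}
Choose $c\in(0,1/4)$ such that $(1-4c)(\pi/2+\gamma)\ge\pi/2+\gamma/2$, and put
\[
\beta=1-c^2/16,\qquad\mathcal I=[1-c^2/4,\,1-c^2/8].
\]
We choose $\ve$ at the end. In this proof $W^-=W_2^-$, and $W^+(\tau)=e^{i\theta_1+i\om t_1}W_2^+(\tau+vt_1)$ is the profile of the shifted solution. For $|vp|\le\beta$ let
\[
k=i\sqrt{\om-vp},\qquad n^\pm(\tau)=\partial_yW^\pm(0,\tau)+ikW^\pm(0,\tau).
\]
If also $|\im p|<1$, let
\[
I(p)=\int_{-\infty}^0e^{ip\tau}n^-d\tau+\int_0^\infty e^{ip\tau}n^+d\tau,\qquad J(p)=2\cosh(\pi p/2)\,I(p).
\]
By \eqref{asym},
\begin{equation}\label{J0}
J(0)=-4(1-\varrho)\int_\R\frac{d\tau}\varphi+O(v)=-\frac{2\pi(1-\varrho)}{\sqrt\varrho}+O(v).
\end{equation}

\emph{Continuation of $J$.} Let $Q(\tau)=\int_{-\infty}^\tau e^{ip\tau'}n^-d\tau'$ and $a_\pm=-3\ve\pm i\pi/2$. By \eqref{anti}, $Q(a_+)=-e^{-\pi p}Q(a_-)$. Hence
\[
2\cosh(\pi p/2)\,Q(0)=-\sum_\pm e^{\pm\pi p/2}\int_0^{a_\pm}e^{ip\tau}n^-d\tau .
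\]
Treating $n^+$ in the same way, with $a'_\pm=3\ve\pm i\pi/2$, we obtain
\[
J(p)=\sum_\pm\Big(\int_0^{a'_\pm}e^{ip(\tau\mp i\pi/2)}n^+d\tau-\int_0^{a_\pm}e^{ip(\tau\mp i\pi/2)}n^-d\tau\Big).
\]
This formula is holomorphic on the whole disc $|vp|\le\beta$.

We integrate along the imaginary axis up to $\pm i(\pi/2-4\ve)$, and then along straight segments. On the latter $|\tau\mp i\pi/2|\le4\ve$, so they contribute $O(e^{4\ve/v})$. On the imaginary axis, where $\tau=ivs$, only the difference $n^+-n^-$ appears, and the exponential is at most $e^{\beta\pi/2v}e^{-\beta|s|}$. Moreover,
\[
|n^+-n^-|\lesssim|V_2(0,s)|+|V_2'(0,s)|+|t_1|+|\theta_1| .
\]
By \eqref{vertical} and the Cauchy--Schwarz inequality, this part is
\[
\lesssim e^{\beta\pi/2v}\big(e^{-\beta\sigma}+|t_1|+|\theta_1|\big)\lesssim e^{3\ve/v}.
\]
Therefore
\begin{equation}\label{Jdisc}
|J(p)|\lesssim e^{4\ve/v}\qquad\text{for }|vp|\le\beta .
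\end{equation}

\emph{Values of $J$ near the threshold.} Let $vp\in\mathcal I$, so that $0<\im k\le c/2$. Put $w^\pm(\tau)=\int_0^\infty e^{-iky}W^\pm dy$. Integration by parts in \eqref{lin} gives
\[
iv\,\partial_\tau(e^{ip\tau}w^\pm)=e^{ip\tau}n^\pm .
\]
This is the linear form of the global relation of \cite{FIS}. It follows that $I(p)=iv(w^-(0)-w^+(0))$. Thus
\[
|I(p)|\lesssim\|e^{cy}\Delta F\|_{L^2},\qquad\Delta F=v(W^--W^+)|_{\tau=0}.
\]
Let $\Delta q=q_2^-(0)-e^{i\theta_1}q_2^+(t_1)$. Both profiles $vW^\pm$ are $O(ve^{-y/2})$, and $\cN-F(0)$ is of third order in $F$. So $|\Delta q(x)-\Delta F(x)|\lesssim v^2e^{-x}\|e^{cy}\Delta F\|_{L^2}$. By this and H\"older's inequality,
\[
\|e^{cy}\Delta F\|_{L^2}\lesssim\|e^{cx}\Delta q\|_{L^2}\le\|\Delta q\|_{L^2}^{1-4c}\,\|e^{x/4}\Delta q\|_{L^2}^{4c}\lesssim\|\Delta q\|_{L^2}^{1-4c}.
\]
If the claimed inequality fails, we therefore have
\begin{equation}\label{Jint}
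|J(p)|\lesssim e^{\pi/2v}e^{-(\pi/2+\gamma/2)/v}=e^{-\gamma/2v}\qquad\text{for }vp\in\mathcal I .
\end{equation}

Let $c_0>0$ be the harmonic measure of $\mathcal I$, seen from $0$, in the disc of radius $\beta$ slit along $\mathcal I$. It depends only on $\gamma$. The two-constants theorem, \eqref{Jdisc} and \eqref{Jint} give
\[
|J(0)|\lesssim e^{(4\ve-c_0\gamma/2)/v}.
\]
If $\ve<c_0\gamma/8$, this contradicts \eqref{J0} for small $v$.
\end{proof}

\subsection{From the turning time to infinity}

The following estimate is a variant of the localized energy method of \cite{MM06}. What matters is that it loses only a factor $e^{o(1/v)}$ over times of order $v^{-2}$.

\begin{lemma}\label{stab}
There is $C$ such that the following holds for $T\ge2$, with $\Gamma_T=T^C\exp(Cv^{-3/4})$. Let $q$ solve \eqref{nls}, let $g=q-q^+$, and let $t',t''\in[-1,T]$. If $\|g(t')\|_{H^1}\le\Gamma_T^{-2}$, then $\|g(t'')\|_{H^1}\le\Gamma_T\|g(t')\|_{H^1}$.
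\end{lemma}

\begin{proof}
By \eqref{real} and time reversal, for $t\ge-1$ there is $S=\Sigma_{1,v/2}(\cdot\,;X,\theta)$ with
\begin{equation}\label{realplus}
\begin{gathered}
\|q^+-S\|_{H^1}+|X_t-v|+|\theta_t-\om|\lesssim ve^{-vt},\\
X=\log(1/v)+vt+O(1).
\end{gathered}
\end{equation}
Put $\lambda(t)=(ve^{-vt})^{1/4}+(3+t)^{-1}$, so that $e^{-X/2}\lesssim\lambda^2$ and $v/X\lesssim\lambda$. We work on an interval where $\|g\|_{H^1}\le\lambda^2$.

Let $\chi$ be a cutoff on the first edge, equal to $0$ for $x\le1/4$ and to $1$ for $x\ge1/2$. With $S_0=\chi S$,
\[
ig_t+g''+4|S_0|^2g+2S_0^2\bar g=r,\qquad\|r\|_{H^1}\lesssim\lambda^2\|g\|_{H^1},
\]
and $r$ is continuous at the vertex. Define
\begin{align*}
\mathcal B={}&\int_{\mathcal G}\Big(|g'|^2+\big(1+\tfrac{v^2}4\big)|g|^2-4|S_0|^2|g|^2-2\re(\bar S_0^2g^2)\Big)\\
&+\alpha|g_1(0)|^2-v\int_0^\infty\chi(x/X)\im(\bar g_1g_1')\,dx .
\end{align*}
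We have $S_t=-vS'+i(1+v^2/4)S+O(\lambda^2)$. So, as on the line, the terms of $d\mathcal B/dt$ that contain the potential cancel up to $O(\lambda^2\|g\|_{H^1}^2)$. The terms containing derivatives of $\chi(x/X)$ are $O(vX^{-1}\|g\|_{H^1}^2)$. Hence $|d\mathcal B/dt|\lesssim\lambda\|g\|_{H^1}^2$.

Let $a_l=\im\int\bar g_1\chi Z_l$, where $Z_1,\dots,Z_4$ are the products of $e^{i(vx/2+\theta)}$ with
\[
i\sech y,\qquad(\sech y)',\qquad(y\sech y)',\qquad iy\sech y\qquad(y=x-X).
\]
The first two span the kernel of the linearized operator, and the last two are mapped into that kernel. Thus
\begin{align*}
|\partial_ta_1|+|\partial_ta_2|&\lesssim\lambda^2\|g\|_{H^1},\\
|\partial_ta_3|+|\partial_ta_4|&\lesssim|a_1|+|a_2|+\lambda^2\|g\|_{H^1}.
\end{align*}
Since $X$ is large, Weinstein's coercivity and a partition of unity show that, for a large constant $C_1$,
\[
\mathcal Q:=\mathcal B+C_1(a_3^2+a_4^2)+C_1\lambda^{-2}(a_1^2+a_2^2)\simeq\|g\|_{H^1}^2+\lambda^{-2}(a_1^2+a_2^2).
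\]
The bounds above give $|d\mathcal Q/dt|\lesssim(\lambda+|\lambda_t|/\lambda)\mathcal Q$. Since $\lambda$ is decreasing, the coefficient has integral $\lesssim v^{-3/4}+\log T$ on $[-1,T]$. Gronwall's lemma gives the estimate. For $C$ large, it also keeps $\|g\|_{H^1}<\lambda^2$ on $[-1,T]$, by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence was shown in \eqref{real}. Suppose there is a second incoming soliton. After reversing time and adjusting the time origin and the phase, we get a solution whose difference $g$ from $q^+$ is $O(T^{-n})$ at time $T$, for every $n$. Lemma \ref{stab} with $T\to\infty$ gives $g(0)=0$. This proves uniqueness.

By \eqref{tstar}, it suffices to prove the bounds for $q=q^-$ and $t\ge T:=20/v^2$. We may assume $\gamma<1/2$. Note that $\Gamma_{T+1}=e^{o(1/v)}$.

\emph{The time $T$.} Proposition \ref{upper}, Lemma \ref{stab} and \eqref{realplus} give
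\begin{equation}\label{upT}
d(T)\le\|q(T)-S(T)\|_{H^1}\le e^{-(\pi/2-o(1))/v}.
\end{equation}
Suppose that $\|q(T)-\Sigma_{1,v/2}(\cdot\,;y,\theta')\|_{H^1}\le e^{-(\pi/2+2\gamma)/v}$ for some $y,\theta'$. By \eqref{upT}, $(y,\theta')$ is within $e^{-(\pi/2-o(1))/v}$ of $(X(T),\theta(T))$, with phases taken modulo $2\pi$. Since $X_t\simeq v$, there are $t_1,\theta_1$ such that
\[
X(T+t_1)=y,\qquad\theta(T+t_1)+\theta_1=\theta',\qquad|t_1|+|\theta_1|\le e^{-(\pi/2-o(1))/v}.
\]
By \eqref{realplus}, $\|q(T)-e^{i\theta_1}q^+(T+t_1)\|_{H^1}\le2e^{-(\pi/2+2\gamma)/v}$. Lemma \ref{stab}, applied backwards in time to $e^{-i\theta_1}q(\cdot-t_1)$, then gives
\[
\|q(0)-e^{i\theta_1}q^+(t_1)\|_{H^1}<e^{-(\pi/2+\gamma)/v}.
\]
This contradicts Proposition \ref{lower}. Since $\gamma$ is arbitrary,
\begin{equation}\label{atT}
d(T)=e^{-(\pi/2+o(1))/v}.
\end{equation}

\emph{Later times.} Consider the maximal interval starting at $T$ on which $d(t)\le v^2$. There the center $y(t)$ of the soliton, defined by the usual orthogonality conditions, satisfies $y_t=v+O(d+e^{-y/2})$. Hence
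\[
y(t)\ge20/v+v(t-T)/2 .
\]
Take smooth functions $\chi_0,\chi_1\ge0$ on $\mathcal G$ with $\chi_0^2+\chi_1^2=1$ and $|\chi_j'|\lesssim v$. We require $\chi_1$ to be supported in $x\ge1/v$ on the first edge, and to equal $1$ for $x\ge2/v$.

The function $u=\chi_1q$ solves the NLS on the line with a source that is bounded in $L^2$ and supported in $[1/v,2/v]$. By item 4 of Section 2,
\begin{equation}\label{drift}
\Big|\frac d{dt}z(u(t))\Big|\lesssim e^{-9/v}e^{-v(t-T)/4}.
\end{equation}
Since $E$ and $M$ are conserved, the quantity
\[
\mathcal D(t)=(E+5M)(q)-(E+5M)(\Sigma[u(t)])
\]
is constant up to $O(\delta)$, where $\delta=e^{-8/v}$.

The $H^1$-norm of $q$ on the support of $\chi_0$ is $\lesssim d_*+\delta$. The localization formula for the energy therefore gives
\begin{align*}
\mathcal D&=\cR(u)+(E+5M)(\chi_0q)-\int(\chi_0'^2+\chi_1'^2)|q|^2-2\int\chi_0^2\chi_1^2|q|^4\\
&=\cR(u)+(E+5M)(\chi_0q)+O(v^2d_*^2+\delta).
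\end{align*}
Here $(E+5M)(\chi_0q)\simeq\|\chi_0q\|_{H^1}^2\gtrsim\|q-u\|_{H^1}^2$. With \eqref{equiv} we obtain
\begin{equation}\label{Dequiv}
d_*^2\lesssim|\mathcal D|+\delta,\qquad|\mathcal D|\lesssim d_*^2+\delta .
\end{equation}

Let $\eta,\xi$ be the parameters of $\Sigma[u]$. By \eqref{trace}, the mass and energy of $\Sigma[u]$ differ from those of $q$ by $O(d_*^2+\delta)$. Those of $q$ equal those of $\Sigma_{1,v/2}$, and $\xi=v/2+O(v^2)$. Hence
\begin{equation}\label{param}
|\eta-1|+v|\xi-v/2|\lesssim d_*^2+\delta .
\end{equation}
By \eqref{equiv} and \eqref{param}, $d^2\lesssim d_*^2+\delta$.

By \eqref{atT}, $\delta$ is negligible compared with $d(T)^2$. So \eqref{Dequiv} and the near constancy of $\mathcal D$ give
\[
d_*(t)\simeq d(t)\simeq d(T)
\]
on the whole interval, with constants independent of $t$ and $v$. In particular $d(t)$ never reaches $v^2$, and the interval is $[T,\infty)$. The theorem follows from \eqref{atT}.
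\end{proof}

The parameters of the soliton change by the square of the defect.

\begin{cor}
As $t\to+\infty$, the eigenvalue $z(\chi_1q(t))$ of the reflected wave converges to that of a soliton with amplitude $\eta_+$ and speed $v_+$, and
\[
|\eta_+-1|+|v_+-v|=e^{-(\pi+o(1))/v}\qquad\text{as }v\to0 .
\]
\end{cor}

\begin{proof}
Convergence follows from \eqref{drift}, and the upper bound from \eqref{param}. The limit of $\mathcal D(t)$ is the difference between the values of $E+5M$ at $\Sigma_{1,v/2}$ and at $\Sigma_{\eta_+,v_+/2}$. Its modulus is $\lesssim|\eta_+-1|+|v_+-v|$, and it is $\gtrsim d(T)^2$ by \eqref{Dequiv}.
\end{proof}

By scaling, a soliton of amplitude $\eta$ has a defect $\exp(-(\pi/2+o(1))\eta/v)$. In the normalization of \cite{ACFN12}, where its mass is $M=4\eta$, the exponent is $\pi M/8v$. We have not determined the prefactor. The antiperiodicity \eqref{anti} relies on the cubic nonlinearity, and the corresponding law for other powers remains open.

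\end{document}
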